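# Voronoi Diagrams of Presorted Points in Deterministic Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given n points in the plane, together with their orders by x-coordinate and by y-coordinate, we compute their Voronoi diagram, Delaunay triangulation and Euclidean minimum spanning tree in O(n) worst-case time. The algorithm is deterministic and runs on the real RAM without the floor function. This settles the complexity of a problem going back to Aggarwal, Guibas, Saxe and Shor (1989). The best previous bound was O(n√(log n)) expected time. In every fixed dimension, we also build a compressed quadtree in linear time from the coordinate orders.

## 1. Introduction

Computing a planar Voronoi diagram takes Ω(n log n) time, because the diagram can be used to sort. Is sorting the only obstacle? Aggarwal, Guibas, Saxe and Shor [1] gave a linear-time algorithm for the vertices of a convex polygon and asked what other presorting helps. Chew and Fortune [5] asked explicitly about points sorted in two orthogonal directions.

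### Previous results

- Djidjev and Lingas [6] proved that Ω(n log n) time is still needed if only the x-order is given.
- Chew and Fortune [5] achieved O(n log log n) time after two sorts, but for triangular distance functions rather than the Euclidean metric.
- Buchin and Mulzer [2] showed that, given both orders, there is an algebraic computation tree of linear expected depth. This bounds the operations on coordinates, but not the time needed to decide which operations to perform. They also reduced the problem for *integer* coordinates to word-RAM sorting.
- Van der Hoog, Rotenberg, Spalding-Jamieson and Wulf [10] gave the first o(n log n) algorithm for real coordinates, in 2026. It is randomized and takes **O(n√(log n)) expected time**.

To my knowledge, the last bound is the best known, and no deterministic o(n log n) algorithm was known.

### New results

A point set in ℝᵈ is *presorted* if, for each coordinate, we are given a permutation that sorts it by that coordinate.

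**Theorem 1.** The Voronoi diagram, Delaunay triangulation and Euclidean minimum spanning tree of n presorted planar points in general position can be computed deterministically in O(n) time.

Fix a constant α ≥ 2. Following [12], an *α-compressed quadtree* for P is a tree of axis-parallel cubes whose root contains P. A cube with at most one point of P is a leaf. Every other cube either is split into 2ᵈ equal children, or has a single child. A single child is a subcube that contains the same points of P and has at most 1/α times the side length. It need not be aligned with its parent. All our cubes are half-open.

**Theorem 2.** For fixed d and α, an α-compressed quadtree with O(n) nodes for n distinct presorted points in ℝᵈ can be computed deterministically in O(n) time.

Both theorems rest on a combinatorial result. A *height list* on a set Q is a linear order of Q with a nonnegative height on each gap between consecutive elements. It defines a distance: ρ(p,q) is the largest height between p and q, and ρ(p,p) = 0. This distance satisfies the ultrametric inequality ρ(p,r) ≤ max(ρ(p,q), ρ(q,r)).

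**Theorem 3.** Given two height lists on the same n elements, with distances ρ₁ and ρ₂, a height list with distance max(ρ₁,ρ₂) can be computed deterministically in O(n) time. Heights are only copied and compared.

### Approach

Our approach resembles the one that Khramtcova and Papadopoulou [11] used for farthest-segment Voronoi diagrams, extending Chew's method of deletion and reinsertion [4]. Their intermediate structures are not diagrams of subsets of the sites. They are relaxed structures defined from a given one-dimensional sequence, in which each piece of a disconnected region is a separate object. A deleted element returns through a *tentative re-entry point*, which may be wrong but is cheap to correct on average.

We work with two sequences at once. Blocks of the two sorted lists define a relaxed decomposition, in which a true cluster may be scattered over many pieces but cuts only a few (Section 3). We delete all but one point of each piece, solve the small remaining problem, and use each survivor as the tentative re-entry point for its piece (Section 4). No lemma of [11] is needed.

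The main difficulty is to build the decomposition in constant time per point. For this we extend the "sketch, search, repair, search again" method of fusion trees [8] from searching one list to merging two.

### Model and cited tools

We use the standard real RAM [7]. Real registers support +, −, ×, / and comparisons. Integer registers hold O(log n) bits and support addressing and the usual word operations. As in [10], word operations on such short integers can be simulated if the machine lacks them. Reals are never converted to integers. Every lookup table is built by the algorithm within the stated time. Logarithms are base 2.

Besides radix sort, we use two published results.

**(R)** The Cartesian tree of an array, obtained by recursively splitting at a maximum, can be built in linear time. After linear preprocessing, the position of the maximum in any subarray can be found in O(1) time [9].

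**(LM)** Let α be a sufficiently large constant. Given a linear-size α-compressed quadtree for a planar point set, its Euclidean minimum spanning tree and Delaunay triangulation can be computed deterministically in linear time, without the floor function (Löffler and Mulzer [12]).

General position, including distinct pairwise distances, is assumed only to invoke (LM).

## 2. Theorem 3 as a sorting problem

Replace each height by the triple (height, list, position). Compare triples lexicographically, and regard all of them as greater than 0. Forgetting the last two entries commutes with taking maxima. We may therefore assume, throughout Sections 2–4, that all heights are distinct and positive.

Put ρ = max(ρ₁,ρ₂), which is an ultrametric. A *ball* is a set B(c,δ) = {p ∈ Q : ρ(c,p) < δ} with c ∈ Q and δ > 0. A ball *crosses* a set if it contains some but not all of its elements.

Define the *split tree* of a nonempty set X ⊆ Q as follows. If |X| ≥ 2, take the highest gap, in either list, that has elements of X on both sides. Make those two sides the left and right children, and recurse. Let ≺ be the leaf order of the split tree of Q.

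The heights used decrease strictly down the tree, and ρ(p,q) is the height used at the lowest common ancestor of p and q. This gives two facts.

**(F1)** We have p ≺ q exactly when p precedes q in the list containing the gap of height ρ(p,q). By (R), both ρ and ≺ can be evaluated in O(1) time. The split tree of any subset also has leaf order ≺.

**(F2)** If p ≺ q ≺ r, then ρ(p,r) = max(ρ(p,q), ρ(q,r)). Hence balls, and also closed balls {p : ρ(c,p) ≤ δ}, are intervals of ≺.

By (F2), listing Q in the order ≺, with consecutive distances as heights, solves the problem. **It remains to sort by ≺ in linear time.**

The algorithm is recursive. A subset inherits both linear orders, with the ρ₁- and ρ₂-distances of consecutive elements as heights. These heights are still distinct, and ρ and ≺ are unchanged. The inherited lists for all parts of a partition can be built in linear total time.

### Parameters

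Let n be the original input size and L = ⌈log n⌉. We assume that n exceeds a sufficiently large constant. From now on Q denotes the current instance, m = |Q| and λ = ⌈log m⌉. The instance is

- *tiny* if m ≤ L/2;
- *medium* if it is not tiny and λ ≤ L^{1/3};
- *large* otherwise.

For an instance that is not tiny, set

$$
w=\begin{cases}\lceil\lambda^{2/3}\rceil&\text{(large)},\\ \lceil\log\lambda\rceil+2&\text{(medium)},\end{cases}
\qquad \sigma=2^w,\qquad k=\lceil\lambda/w\rceil .
$$

Since m > L/2 is sufficiently large, we have 2k ≤ 2λ < σ and σ¹⁶ < m.

## 3. The relaxed decomposition

This section proves the following.

**Proposition 4.** If Q is not tiny, then in O(m) time we can partition it into at most m/σ groups, each of size at most σ⁵, so that every ball crosses at most σ⁵ groups.

### 3.1 Blocks, staircases and cells

Write the rank of each point in each list, a number in {0,…,m−1}, with k digits in base σ. A *block of depth i* in a list is a nonempty set consisting of all points with given first i digits. The blocks of a list are intervals of that list and form a tree of degree at most σ. Blocks of depth k are singletons. Blocks of different depths count as different objects even if they are equal as sets.

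The *diameter* of a block is the largest height inside it, in its own list, or 0 for a singleton. The two lists have O(m/σ) blocks of depth less than k. Sort these together by decreasing diameter, breaking ties by increasing depth and then arbitrarily. This takes O(λm/σ) = O(m) time.

Call the position of a block in this order its *time*. Times are distinct λ-bit integers, and a parent has a smaller time than its children. The blocks containing a point p thus give two increasing sequences of times,

$$
\mathbf a=(a_0,\dots,a_{k-1})\ \text{ in list 1},\qquad
\mathbf b=(b_0,\dots,b_{k-1})\ \text{ in list 2}.
$$

Each sequence depends only on the block of depth k−1 containing p. So there are only O(m/σ) sequences in all.

A *state* is a pair (i,j) ∈ {0,…,k}². States are compared coordinatewise. The *cell* of p at state (i,j) is the pair (I,J), where I is its depth-i block in list 1 and J is its depth-j block in list 2. The points of the cell are those of I ∩ J.

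A *staircase* is a path from (0,0) to (k,k) in which each step increases one coordinate by 1. The *true staircase* of p is obtained by merging **a** and **b** in increasing order. An entry of **a** increases i, and an entry of **b** increases j. With the conventions a₋₁ = b₋₁ = −∞ and aₖ = bₖ = +∞, state (i,j) lies on the true staircase exactly when

$$
a_{i-1}<b_j\quad\text{and}\quad b_{j-1}<a_i. \tag{1}
$$

This condition depends only on the cell. A cell satisfying it is called *genuine*.

**Lemma 5.** Every ball crosses at most σ⁴ genuine cells.

*Proof.* Suppose B(c,δ) crosses the genuine cell (I,J). Take p,q ∈ I ∩ J with p inside the ball and q outside. Then ρ(p,q) ≥ δ, so I or J has diameter at least δ.

Suppose I is not the root block. By (1), its parent has a smaller time than both I and J, so the parent has diameter at least δ. The set U = {u : ρ₁(c,u) < δ} is an interval of list 1 with diameter less than δ. The parent of I meets U, at p, but is not contained in U. It therefore contains the first or the last element of U.

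At most 2k blocks of depth less than k contain one of these two elements. Hence there are at most 1 + 2kσ ≤ σ² choices for I. The same holds for J. ∎

### 3.2 Grouping by keys

Given a staircase π, the *π-key* of a point is a string of 2k digits. Follow π, and at each step write the next digit of the point's rank in the corresponding list. If (i,j) lies on π, then two points have the same π-key prefix of length i+j exactly when they have the same cell at (i,j). A key has O(λ) bits.

**Lemma 6.** Suppose each point has one of σ *classes* and a key of 2k digits, with keys distinct within each class. Suppose each class has a *start length* in {0,…,2k}.

For each point, select the shortest prefix of its key that has at least the start length and is shared by at most σ⁵ points of its class. Group the points by class and selected prefix.

These groups can be found in O(m) time, and each has at most σ⁵ points. At most m/σ³ groups have a prefix longer than their start length.

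*Proof.* Radix sort by class and key. One scan finds the runs with equal class and equal prefix of the start length. Call a run *heavy* if it has more than σ⁵ points. Split every heavy run by its next digit, using σ binary searches, and repeat.

Each point belongs to at most 2k heavy runs, so there are at most 2km/σ⁵ heavy runs. Splitting them takes O(σλ·km/σ⁵) = O(m) time and creates at most 2km/σ⁴ ≤ m/σ³ runs. ∎

### 3.3 Medium instances

Give each point the key of its own true staircase. This key is a function of λ, the two ranks, and the sequences **a** and **b**. Together these occupy O(λ²) = O(L^{2/3}) bits. One table, built once in o(n) time for all medium instances, therefore returns the key in O(1) time. Packing each of the O(m/σ) sequences into a word takes O(km/σ) = O(m) time in total.

Apply Lemma 6 with one class and start length 0. The next step of a true staircase is determined by the current cell. By induction, two points share a key prefix of length u exactly when they are in the same cell after u steps.

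So the groups are distinct genuine cells, and there are at most 1 + m/σ³ of them. With Lemma 5, this proves Proposition 4 for medium instances.

### 3.4 Large instances

Now the sequences need not fit in a word, and we do not compute the true staircases. We compute approximate staircases and repair each in the one place where it matters.

View times as λ-bit strings, most significant bit first. Let Δ(**a**) be the set of positions at which consecutive entries of **a** first differ. It has fewer than k elements. Since **a** is sorted, *any* two of its entries first differ at a position in Δ(**a**).

For a point with sequences **a** and **b**, the *sketch* sk(x) of an entry x is its subsequence of bits at the positions in Δ(**a**) ∪ Δ(**b**). Sketches increase strictly along **a** and along **b**. Merging the two sequences by their sketches, with ties resolved in favor of **a**, defines the point's *blind staircase*.

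**Lemma 7 (repair).** Let (i,j) be a state on the blind staircase of p. Then the true staircase of p has a subpath, with at most one turn, that starts at a state ≤ (i,j) and ends at a state ≥ (i,j).

*Proof.* If (1) holds, take the single state (i,j). Otherwise $a_i<b_{j-1}$ or $b_j<a_{i-1}$. We treat the first case, as the second is symmetric.

The blind merge placed $b_{j-1}$ before $a_i$, so $\mathrm{sk}(b_{j-1})\le \mathrm{sk}(a_i)$. Let z be the longest common prefix of these two entries. Then $a_i$ begins with z0 and $b_{j-1}$ begins with z1. The position just after z is not in Δ(**a**) ∪ Δ(**b**), since otherwise $\mathrm{sk}(a_i)<\mathrm{sk}(b_{j-1})$.

It follows that no entry of **a** begins with z1, and no entry of **b** begins with z0. Every entry in the numerical range $[a_i,b_{j-1}]$ begins with z. Within that range, therefore, all entries of **a** precede all entries of **b**.

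Let j₀ be the index of the first entry of **b** beginning with z. Let i₁−1 be the index of the last entry of **a** beginning with z. The part of the true staircase that processes this range consists of the two straight segments

$$
(i,j_0)\longrightarrow(i_1,j_0)\longrightarrow(i_1,j).
$$

Since j₀ < j and i₁ > i, this is the required path. ∎

Call the path constructed in this proof the *repair path* of p at (i,j).

**Lemma 8.** After O(m) preprocessing of a large instance, each of the following can be computed in O(1) time:

1. the blind staircase of a point;
2. its repair path at a given state of that staircase;
3. its π-key, for any given staircase π.

*Proof.* Here k = O(λ^{1/3}) and log σ ≥ λ^{2/3}. We can afford O(σ) preprocessing time for each of the O(m/σ) sequences. A staircase is encoded in 2k bits.

(1) Store Δ(**a**) with each sequence **a**, using O(k log λ) bits. For every possible encoding of Δ(**b**), also store the resulting list of sketches of **a**, packed into 2k² bits. This takes $2^{O(k\log\lambda)}\lambda^{O(1)}=O(\sigma)$ time per sequence. Do the same for each sequence **b**.

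One further table maps two packed lists of sketches to their merge staircase. It takes $2^{4k^2}\lambda^{O(1)}=o(m)$ time to build. A query reads the two sets Δ, then the two lists of sketches, and then the staircase.

(2) Test (1) directly. If it fails, find the length of z by an exclusive-or and a most-significant-bit table of size $2^\lambda\le 2m$. For every sequence, entry and prefix length, precompute the first and last entries of the sequence sharing that prefix. This takes $\lambda^{O(1)}=O(\sigma)$ time per sequence and supplies j₀ and i₁.

(3) Split each rank into its high and low halves, of at most ⌈λ/2⌉ bits each. For each staircase and each of the four halves, tabulate the contribution of that half to the key. The key is the bitwise OR of four table entries. The tables take $4^k\sqrt m\,\lambda^{O(1)}=o(m)$ time to build. ∎

*Proof of Proposition 4 for large instances.* We apply Lemma 6 twice.

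**First pass.** The class of a point is its blind staircase π, its key is its π-key, and the start length is 0. There are at most 4ᵏ ≤ σ classes. We obtain

$$g_1\le\sigma+m/\sigma^3$$

groups. The selected prefix of each point corresponds to a state (i,j) on its blind staircase. Its cell at that state contains at most σ⁵ points of its class.

**Second pass.** The new class of a point is the triple consisting of π, the state (i,j), and its repair path at (i,j). This triple has an O(k)-bit description, so there are at most $2^{O(k)}\le\sigma$ possible classes.

For each class, extend the repair path to a full staircase by any fixed rule, and use the keys of that staircase. The start length is the coordinate sum of the first state of the repair path. The groups of this pass are the output. Both passes take O(m) time, and every group has at most σ⁵ points.

*Crossings.* The last state of the repair path is ≥ (i,j), and the new classes refine the old ones. So a point's cell at that last state contains at most σ⁵ points of its new class. Its selected prefix therefore ends on the repair path, which is part of its true staircase.

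Thus each group lies in a genuine cell, and each such cell is used by at most one group per class. A ball that crosses a group also crosses its cell. By Lemma 5, a ball crosses at most σ·σ⁴ groups.

*Number of groups.* At most m/σ³ groups have a prefix longer than their start length. Consider the other groups of one class. They have distinct cells at the first state of the repair path. That state is ≤ (i,j), so no first-pass group meets two of them. Hence there are at most g₁ such groups per class. The total number of groups is at most

$$
\sigma g_1+m/\sigma^3\le\sigma^2+m/\sigma^2+m/\sigma^3\le m/\sigma. \qquad ∎
$$

## 4. Deletion and reinsertion

The groups need not be intervals of ≺. We now use them to find a partition into true intervals.

**Proposition 9.** If Q is not tiny, then in O(m) time we can partition it into intervals of ≺, each of size at most σ¹⁶, and list these intervals in order.

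*Proof.* **Deletion.** Compute the g ≤ m/σ groups of Proposition 4. Keep one *representative* from each group. Delete the other points, each of which records its representative. Sort the representatives by ≺ in O(gλ) = O(m) time.

Put τ = σ¹⁰. Let R consist of the representatives in positions 1, τ+1, 2τ+1, and so on. Then |R| − 1 ≤ g/τ. Build the split tree of R, which is the Cartesian tree of its consecutive distances.

**Regions.** Identify each node S of this tree with its set of leaves, and fix a point $c_S\in S$. Let $\delta_S$ be the ρ-diameter of the parent of S, or ∞ for the root. Put $B_S=B(c_S,\delta_S)$. Then $B_S\cap R=S$.

If S has children S′ and S″ and diameter h, then

$$
B_{S'}\ \dot\cup\ B_{S''}=\{p:\rho(p,c_S)\le h\}\subseteq B_S. \tag{2}
$$

The two balls are disjoint and lie in the closed ball by the ultrametric inequality. Conversely, let p be in the closed ball. It lies on one side of the unique gap of height h, say the side of S′. Then $\rho(p,c_{S'})$ is at most h and is not equal to h, so $p\in B_{S'}$. The final inclusion holds because $h<\delta_S$.

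Define the *region* of S as $D_S=B_S\setminus(B_{S'}\cup B_{S''})$, with $D_S=B_S$ for a leaf. By (2), the regions partition Q. Membership in a given region can be tested in O(1) time.

Divide $D_S$ into two *halves*: the points before $c_S$ in ≺, and the rest. By (2) and (F2), each half is an interval of ≺. The nonempty halves are our output.

**Regions are small.** A half contains no point of R, except possibly as its first element. It therefore contains at most τ representatives.

A group meeting $D_S$ either lies inside $D_S$, together with its representative, or is crossed by one of the at most three balls defining $D_S$. Hence

$$
|D_S|\le(2\tau+3\sigma^5)\,\sigma^5\le\sigma^{16}.
$$

**Locating one point in O(λ) time.** If $p\in D_S$, then S is exactly the set of points of R nearest to p. Indeed, all points of S are at distance less than $\delta_S$ from p, and all other points of R are at distance at least $\delta_S$. If |S| > 1, then (2) shows that $\rho(p,c_S)$ exceeds the diameter of S, so all points of S are equally far from p.

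To find S, locate p in the sorted set R by binary search. By (F2), distances to p are monotone on each side of this position. Two more binary searches therefore find the first and last nearest points. Look up S by these two endpoints in a sorted table of the nodes.

**Reinsertion.** Locate every representative in this way. For each deleted point, test its representative's region as a tentative re-entry point. If the test fails, locate the point by binary search.

A test can fail only if the point's group is crossed by a ball $B_S$ with S not the root. There are 2(|R|−1) ≤ 2g/τ such balls. Each crosses at most σ⁵ groups of at most σ⁵ points. So at most 2g tests fail, and reinsertion takes O(m + gλ) = O(m) time.

Finally, assign each point to its half. Order the O(|R|) nonempty halves by sorting one point from each, in O(|R|λ) = O(m) time. ∎

**Lemma 10.** After O(n) preprocessing shared by all instances, a tiny instance can be sorted in O(m) time.

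*Proof.* Represent a subset by two m-bit masks, one indexed by each list. For every prefix of either list, compute both masks. This takes O(m) time in total.

Build the split tree from the top. A shared table on ⌊L/2⌋-bit strings gives the first and last element of the current subset in each list. Two range-maximum queries then find its highest separating gap. Bitwise operations with the masks of the prefix ending at that gap produce both children. Each of the m−1 splits takes O(1) time. ∎

**Proof of Theorem 3.** Apply Proposition 9 recursively, sort tiny instances by Lemma 10, and concatenate the results. The instances at any one level are disjoint, so each level costs O(n).

A large instance produces instances with λ′ ≤ 16⌈λ^{2/3}⌉. After three such levels, λ = O(L^{8/27}), which is at most L^{1/3}.

A medium instance produces instances of size at most (8λ)¹⁶. After two such levels, the size is at most $(\log L)^{O(1)}\le L/2$.

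Thus there are at most six levels, and the total time is O(n). ∎

## 5. From height lists to geometry

Let P be a set of n ≥ 2 distinct presorted points in ℝᵈ. In this section heights are ordinary real numbers, and ties are allowed.

### 5.1 One coordinate

Let z₁ ≤ … ≤ zₙ be the values of one coordinate. We assign heights using the one-dimensional fair split tree [3].

Process an index range [i,j], starting with [1,n], as follows. If $z_i=z_j$, give all its gaps height 0. Otherwise let $\mu=(z_i+z_j)/2$ and find g with $z_g\le\mu<z_{g+1}$. Give this gap the height $z_j-z_i$ and the *cut value* μ. Recurse on [i,g] and [g+1,j].

We find g by doubling search from both ends, as in the decision tree of [2, 10]. A split into sizes n₁ and n₂ then costs O(1 + log min(n₁,n₂)). This standard recurrence sums to O(n).

The resulting height list has two properties.

**(a)** The difference of two coordinates is at most their height-list distance. This follows by considering the first split that separates them.

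**(b)** For s > 0, the cut values of any two gaps of height at least s differ by at least s/2. Indeed, the two ranges are nested or disjoint, so one of them lies entirely on one side of the other's cut value. That range has length at least s, and its own cut value is its midpoint.

### 5.2 A hierarchy with a packing property

Build these lists for all d coordinates. Apply Theorem 3 a total of d−1 times to obtain a height list for the maximum ρ of their distances. Let H be the binary tree obtained by recursively splitting this list at a highest gap.

For a node v of H, let ℓ(v) be the ρ-diameter of its points and let box(v) be their closed bounding box. All of this takes O(n) time. Call v *s-maximal* if ℓ(v) < s and v either is the root or has a parent u with ℓ(u) ≥ s.

**Lemma 11.** Every side of box(v) has length at most ℓ(v). A cube of side s meets the boxes of at most 3ᵈ s-maximal nodes.

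*Proof.* The first claim is (a). For the second, cut each coordinate axis at the cut values of the gaps of height at least s, assigning each cut value to the interval on its left. This defines a grid. Two points of P share a grid cell exactly when their ρ-distance is less than s.

The s-maximal nodes are precisely the equivalence classes of this relation. Their boxes therefore lie in distinct grid cells. By (b), a half-open interval of length s contains at most two cut values, so the cube meets at most 3ᵈ grid cells. ∎

### 5.3 Building the quadtree

For a nonempty list Λ of nodes of H, let E(Λ) be the bounding box of their boxes. Let e(Λ) be the maximum of the longest side of E(Λ) and the values ℓ(v) for v ∈ Λ.

The procedure **Build(C,Λ)** processes a cube C of side s.

1. Repeat while possible: discard from Λ a node whose box misses C, or *expand* a node v whose box meets C and which has ℓ(v) ≥ s. Expanding replaces v by its two children.
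2. If Λ is empty or consists of a single leaf of H, make C a leaf and return.
3. If 2α·e(Λ) ≤ s, give C a single child: a subcube of side 2e(Λ) containing E(Λ) ∩ C. Otherwise split C into 2ᵈ equal children.
4. Call Build on each child with a copy of Λ.

The subcube in step 3 is chosen coordinate by coordinate. If C spans [x,x+s) and E(Λ) starts at y, let the subcube start at min(max(x,y), x+s−2e(Λ)).

Begin with Λ containing only the root r of H, and with a cube of side 2ℓ(r) containing P.

The nodes in Λ always have disjoint point sets, which together cover P ∩ C. So step 3 loses no point, and each leaf contains at most one point, which is known. After step 1, every node of Λ is s-maximal, because its parent (if any) was expanded at a cube of side at least s. Lemma 11 gives |Λ| ≤ 3ᵈ.

The running time is therefore O(1) per cube plus O(1) per expansion. We bound both counts.

**There are O(n) expansions.** No expansion occurs at the root cube or at a single child, since every inherited node there has ℓ(v) < s. So if v is expanded at a cube of side s, the parent cube has side 2s. Moreover, v or an ancestor of v survived step 1 at that parent. Hence s ≤ ℓ(v) < 2s.

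Once v is expanded at a cube, it never appears below that cube. The cubes at which v is expanded are thus pairwise disjoint. They all meet box(v) and have sides in (ℓ(v)/2, ℓ(v)], so they lie in a common cube of side 3ℓ(v). By volume, there are at most 6ᵈ of them.

**There are O(n) cubes.** Consider a downward path of non-leaf cubes that all have the same list Λ after step 1. Put e = e(Λ), which is positive because the points are distinct.

Every cube on this path has side s ≥ e/3, since all boxes of Λ meet it and all nodes of Λ have ℓ(v) < s. The second cube on the path has side at most αe, by step 3. Sides at least halve at every step. So the path has length O(log α).

Without an expansion the list can only shrink, and it has at most 3ᵈ elements. Every downward path without expansions therefore has length O(3ᵈ log α) = O(1). Thus each cube lies within O(1) levels below the root or below a cube with an expansion. Since the degree is at most 2ᵈ, there are O(n) cubes.

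**Proof of Theorem 2.** Run Build, count the points in each cube from the bottom up, and delete the descendants of every cube with at most one point. The result is an α-compressed quadtree with O(n) nodes, obtained in O(n) time. If desired, one more traversal shortcuts every maximal chain of cubes with the same points whose side shrinks by a factor of at least α. ∎

**Proof of Theorem 1.** Apply Theorem 2 with d = 2, and then (LM). The Voronoi diagram is obtained from the Delaunay triangulation by duality in linear time. ∎

## 6. Concluding remarks

Theorem 1 is a deterministic linear-time reduction from planar Voronoi diagrams to sorting the two coordinates. Any structure that speeds up these two sorts therefore speeds up the diagram. For example, points given along r chains, each monotone in both coordinates, can be handled in O(n log(r+1)) time by merging. A convex polygon consists of at most four such chains.

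The constants in our analysis are large, and we make no claim of practicality. The algorithm uses radix sort and table lookup on ranks, so it leaves open whether linear time is possible on a pointer machine.
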